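# Van Hove Ferromagnetism: The Ground States of the (t,t′) Hubbard Model near t′ = −t/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all translation invariant ground states of the square lattice Hubbard model with nearest and next-nearest neighbour hopping, for $t'$ near $-t/2$ and a range of low densities that contains the Van Hove density. They are the fully polarized Fermi seas and their mixtures. The repulsion may be arbitrarily weak: at density $\rho$ it suffices that $U\ge\rho^{1-\gamma}$, and the exponent $1$ is optimal. The model is therefore a saturated ferromagnetic metal, and the Van Hove singularity is present in the interacting system. The proof does not use perturbation theory.

## 1 Introduction

In Stoner's theory [St], electrons with an on-site repulsion $U$ polarize when $U$ times the density of states at the Fermi level exceeds one. In two dimensions, a saddle point on the Fermi surface makes the density of states infinite, so the theory predicts ferromagnetism at arbitrarily weak coupling. This prediction ignores correlations, which screen the repulsion [Ka]. Recent work [TC] argues that it fails at a single ordinary saddle point.

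Feldman and Salmhofer [FS1, FS2] began the mathematical study of such Fermi surfaces. They asked whether Van Hove singularities occur in interacting systems at all, and what their effects are. Their results hold to all orders in perturbation theory, with the Fermi surface fixed by a counterterm. We answer both questions, in a range of parameters and without counterterms, for the ground states of their main example. This is the Hubbard model on $\mathbb Z^2$ with interaction $U\sum_xn_{x\uparrow}n_{x\downarrow}$ and dispersion relation
$$\epsilon(k)=(1-\cos k_1)(1-\cos k_2)+\delta\,(2-\cos k_1-\cos k_2).$$
Up to a constant, $\epsilon=-2t(\cos k_1+\cos k_2)-4t'\cos k_1\cos k_2$ with $t=\frac12(1+\delta)$ and $t'=-\frac14$. For $\delta>0$ there are nondegenerate saddle points at $(\pi,0)$ and $(0,\pi)$, with energy $2\delta$.

Ferromagnetism in this regime was predicted by Hlubina, Sorella and Guinea [HSG] from Monte Carlo and T-matrix calculations. It also appears in truncated renormalization group flows [HS, KK], and belongs to the low density scenario of [MH, PD]; see also [WP]. The rigorous examples of Hubbard ferromagnetism known to us are of other kinds:

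- one hole at $U=\infty$ [Na], or unequal sublattices [Li];
- flat or nearly flat bands at special fillings [Mi, Ta, KN];
- multi-band metals with some parameters infinite [TT, LLW].

We know of no earlier proof for the $(t,t')$ model on the square lattice at positive density.

The proof has three parts. The Fermi sea is a cross with two long thin arms, so it contains electrons that move along rows and electrons that move along columns. In Section 3 we show that their crossings align all spins locally. A similar picture underlies [LLW], where rows and columns are different orbitals with Hund coupling.

In Section 4 we show that locally aligned electrons obey the Pauli principle of spinless fermions. For classical spins this is familiar from double exchange [AH]. We need a quantum version whose errors vanish on polarized states and are summable over the shells around the Fermi surface. We use the shell decomposition as in [FS1], and the positivity of an operator cubic in the fields as in [Er].

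Section 3 needs enough electrons to be present. In Section 5 we show that a shortage of them costs energy.

Let $dk$ be the normalized measure on the Brillouin zone. A *ground state* is a translation invariant state that minimizes the energy per site at chemical potential $\mu$. For a unit vector $\mathbf n\in\mathbb R^3$, let $\omega_{\mathbf n}$ be the quasi-free state in which the modes with $\epsilon(k)<\mu$ and spin along $\mathbf n$ are filled and all others are empty. Its density is $\rho=|\{\epsilon<\mu\}|$.

**Theorem 1.1.** *For each $0<\gamma<\frac12$ there is $\mu_0>0$ with the following property. Assume that*

- $0<\mu\le\mu_0$,
- $|\delta|\le\mu$,
- $U\ge\mu^{1/2-\gamma}$.

*Then*

1. *The ground states are exactly the mixtures of the states $\omega_{\mathbf n}$.*
2. *In every ground state the momentum distribution, summed over spin, is the indicator function of $\{\epsilon<\mu\}$, and $\langle\mathbf S_x\cdot\mathbf S_y\rangle\to\rho^2/4$ as $|x-y|\to\infty$.*
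3. *The same states are the minimizers of the energy per site among translation invariant states of density $\rho$.*

For every fixed $U>0$ and all small $\delta>0$, the theorem covers a neighbourhood of $\mu=2\delta$. At $\mu=2\delta$ the interacting Fermi surface passes through both saddle points. The compressibility $d\rho/d\mu$ equals the density of states of one spin species, so it diverges logarithmically there.

The condition on $U$ is sharp up to $\gamma$. Adding electrons of opposite spin near $k=0$ to $\omega_{\mathbf n}$ lowers the energy if $U\rho<\mu$, and $\rho\asymp\mu^{1/2}\log(1/\mu)$. So the threshold for saturation is $U=\rho^{1+o(1)}$, which is the order given by Stoner's criterion.

Our $\mu_0$ is extremely small. We make no claim for fixed $t'/t$ away from $-\frac12$, or about the total spin in a finite box.

## 2 General bounds

### 2.1 Scales and shells

Let $\ell$ be the power of $4$ with $10\le\mu\ell^2<160$, and let $J=\log_2\ell$. With a small constant $\alpha_0=\alpha_0(\gamma)$, put
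$$\Lambda_1=2^{\lfloor\alpha_0J\rfloor},\qquad\Lambda_2=\Lambda_1^{100},\qquad D=\Lambda_2^{100},\qquad\Lambda_3=D^4.$$
We take $\alpha_0$ so small that $\Lambda_3\le U\ell$. The letters $C,c$ denote absolute constants, and $x\lesssim y$ means $x\le CJ^Cy$. We write $\langle x\rangle=1+|x|$ for points of the plane.

Let $\epsilon_0$ be $\epsilon$ at $\delta=0$, and let $w=(\mu-\epsilon)_+$. The Fermi sea is covered by the rectangles
$$|k_1|\le C2^{-i},\quad|k_2|\le C2^i/\ell\qquad(0\le i\le J),\tag{2.1}$$
and $|\nabla\epsilon|\le C/\ell$ where $\epsilon_0\le C\mu$. For $\lambda\ge1$ and $s\le\frac12$,
$$|\{\epsilon_0\le\lambda^2\mu\}|\lesssim\lambda/\ell,\qquad|\{|\epsilon-\mu|\le s\mu\}|\le Cs(J+|\log s|)/\ell.\tag{2.2}$$
For the second bound, write $\epsilon+\delta^2=\xi_1\xi_2$ with $\xi_i=1+\delta-\cos k_i$, and assume $\xi_2\ge\xi_1$. At fixed $k_2$, the measure in $k_1$ is at most $Cs(\mu/\xi_2)^{1/2}$ if $\xi_2\le\frac14$. Otherwise it is at most $Cs\mu(|\mu-\delta(1-\cos k_2)|+s\mu)^{-1/2}$. Now integrate over $k_2$.

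A *symbol* $m$ has *scale* $L$ and *height* $\|m\|$ if $|\partial^\nu m|\le C_\nu\|m\|L^{|\nu|}$ for all $\nu$. Let $f$ be its inverse Fourier transform and $f_y=f(\cdot-y)$. We use two standard bounds:
$$\sum_x\langle x/L\rangle^N|f(x)|^2\le C_N\|m\|^2|\mathrm{supp}\,m|,\qquad\sum_y\omega(y)\Big\|\sum_xf_y(x)Y(x)\Big\|^2\le C_N\|m\|^2\sum_x\omega(x)\|Y(x)\|^2.\tag{2.3}$$
Here $Y$ takes values in a Hilbert space, and $\omega$ is comparable to $\langle(x-x_0)/L'\rangle^{\pm N}$ with $L'\ge L$.

Fix a ground state, with GNS vector $\Psi\in\mathcal H$ and momentum distribution $0\le n(k)\le2$. Put
$$K=\ell^3\Big(\int(\epsilon-\mu)_+n\,dk+U\langle n_{0\uparrow}n_{0\downarrow}\rangle\Big),\qquad G=\ell^3\int w\,(n-1)\,dk.$$
Its energy per site exceeds that of $\omega_{\mathbf n}$ by $\ell^{-3}(K-G)$. Hence
$$0\le K\le G.\tag{2.4}$$

### 2.2 Singlet amplitudes

Let $c_\sigma(u)=\sum_xu(x)c_{x\sigma}$, and let $\mathbf 1_z$ be the delta function at $z$. For $\Phi\in\mathcal H$ define
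$$c(u)\Phi=\sum_\sigma|\sigma\rangle\otimes c_\sigma(u)\Phi\in\mathbb C^2\otimes\mathcal H,\qquad B(u,v)=c_\uparrow(u)c_\downarrow(v)-c_\downarrow(u)c_\uparrow(v),$$
$$n_\Phi(u)=\|c(u)\Phi\|^2,\qquad s_\Phi(u,v)=\|B(u,v)\Phi\|^2.$$
We drop the subscript when the vector is clear. Fourier transforms are normalized so that $n_\Psi(u)=\int|\hat u|^2n\,dk$. The form $B$ is symmetric, $s(u,v)\le2\|u\|^2n(v)$, and
$$c_\sigma(e)B(u,v)+c_\sigma(u)B(v,e)+c_\sigma(v)B(e,u)=0.\tag{2.5}$$

A *cell* $\mathcal C$ is a finite orthonormal family together with a threshold $t$. Let $N$ be its number operator. The cell is *absent* on the range of $Z=1(N\le t)$, and *present* on the complement.

Each $c_\sigma(u)$ is a sum of two operators of norm at most $\|u\|$, one preserving $N$ and one lowering it by one. So it can be moved through $Z$ or $(N+t)^{-1/2}$ at the cost of a constant factor and a shift of the threshold by one. All our thresholds exceed $c\Lambda_1$ and only boundedly many such moves occur, so we do not display the shifts. The thresholds in the definitions of $V$ and $A$ below are doubled to absorb them.

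Put $s^{\mathcal C}(u)=\sum_{e\in\mathcal C}\|(N+t)^{-1/2}B(e,u)\Phi\|^2$.

**Lemma 2.1.** *We have $s^{\mathcal C}(u)\le2n(u)$ and*
$$\|(1-Z)B(u,v)\Phi\|^2\le C\|v\|^2s^{\mathcal C}(u)+C\|u\|^2s^{\mathcal C}(v).$$
*If $\mathcal C'$ is a cell orthogonal to $\mathcal C$, then*
$$\sum_{e'\in\mathcal C'}\|(1-Z)(N'+t')^{-1/2}B(e',u)\Phi\|^2\le Cs^{\mathcal C}(u)+\frac{C\|u\|^2}{tt'}\sum_{e,e'}s(e,e').$$
*The projection onto the presence of a further cell, whose number operator commutes with $N$ and $N'$, may be inserted on both sides.*

*Proof.* For every vector $\Xi$, the sum $\sum_{e,\sigma}\|(N+t)^{-1/2}c_\sigma(e)\Xi\|^2$ lies between $\frac12\|(1-Z)\Xi\|^2$ and $\|\Xi\|^2$. The upper bound gives the first claim. For the second, use the lower bound with $\Xi=B(u,v)\Phi$ and insert (2.5). For the third, do the same with $\Xi=(N'+t')^{-1/2}B(e',u)\Phi$, and use the upper bound for $\mathcal C'$ on the term in which $c_\sigma(e')$ stands in front. ∎

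Let $\psi^\lambda$ have symbol $\chi(\epsilon_0/\lambda^2\mu)$, where $\chi$ is smooth, equals $1$ on $[0,10]$ and vanishes beyond $20$.

**Lemma 2.2.** *For $1\le\lambda\le\Lambda_3$,*
$$\|\psi^\lambda\|^2\lesssim\lambda/\ell,\qquad n_\Psi(\mathbf 1_0-\psi^\lambda)\lesssim K/\lambda^2\ell,\qquad s_\Psi(\psi^\lambda,\psi^\lambda)\lesssim K/\lambda\ell^2.$$

*Proof.* The first bound is (2.2). The second holds because $\epsilon-\mu\ge\epsilon_0/2$ when $\epsilon_0\ge10\mu$. For the third, $s(\mathbf 1_0,\mathbf 1_0)\le4K/U\ell^3\le4K/\lambda\ell^2$. Moreover $B(\mathbf 1_0,\mathbf 1_0)-B(\psi^\lambda,\psi^\lambda)$ is the sum of $B(\psi^{2\lambda'}-\psi^{\lambda'},\psi^{2\lambda'}+\psi^{\lambda'})$ over $\lambda'=\lambda,2\lambda,\dots$. Each term applied to $\Psi$ has squared norm $\lesssim K/\lambda'\ell^2$. ∎

### 2.3 Reference spins

Fix a Meyer function $\phi$ on $\mathbb R$. That is, $\hat\phi$ is smooth, even and nonnegative, equals $1$ on $[-3,3]$, is supported in $[-3.2,3.2]$, and satisfies $\sum_n\hat\phi(\xi+2\pi n)^2=1$. Then $\phi\ge c$ on $[-\frac12,\frac12]$.

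Put $\phi_L(x)=L^{-1/2}\phi(x/L)$ and $v_d(x)=e^{3ix/8d}\phi_{32d}(x)$. The *full orbitals* are the translates of
$$g^C=v_1\otimes\phi_\ell,\qquad g^R=\phi_\ell\otimes v_1,\qquad g^0=v_{\sqrt\ell}\otimes v_{\sqrt\ell}$$
by $32\mathbb Z\times\ell\mathbb Z$, by $\ell\mathbb Z\times32\mathbb Z$ and by $(32\sqrt\ell\,\mathbb Z)^2$ respectively. They are orthonormal, and their momenta lie in $\{\epsilon\le\mu/4\}$. The translates of $g^0$ are the *core orbitals*, denoted $a,a'$. Let
$$E=\sum_{g=g^C,g^R,g^0}\mathrm{Prob}(g\text{ is not singly occupied})=\sum_g\big(1-n(g)+\tfrac12s(g,g)\big).\tag{2.6}$$

Tile the plane by *blocks* $b$ of side $H=\ell/\Lambda_2^2$, with centres $z_b$. The core orbitals centred in $b$ form a cell with threshold $t=\vartheta H^2/\ell$ and projection $Z_b$. Here $\vartheta$ is a small constant.

We attach $2n_0$ qubits to each block, where $n_0=\lfloor t/8\rfloor$. To this end enlarge $\mathcal H$ by $2n_0$ dummy qubits per block, in a fixed state. In each joint eigenspace of the core occupation numbers, proceed as follows.

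- If $b$ is present, list its first $2n_0$ nonempty orbitals. The $r$-th qubit is the spin of the $r$-th orbital if that orbital is singly occupied, and the $r$-th dummy otherwise.
- If $b$ is absent, use the dummies.

The first $n_0$ qubits of a block are its *ordinary* qubits, denoted $\alpha,\beta$. The others are *anchors*, denoted $*$. All qubit operators commute with $c_\sigma(u)$ when $u$ is orthogonal to the core orbitals.

The factor $\mathbb C^2$ in $c(u)\Phi$ is one more qubit, labelled $0$. Let $F_{\alpha\beta}=1-2P_{\alpha\beta}$ be the swap of two qubits, so that $P_{\alpha\beta}$ projects onto the singlet and $P_{\alpha\alpha}=0$. For any three qubits,
$$\|P_{12}\Xi\|\le\|P_{13}\Xi\|+\|P_{23}\Xi\|.\tag{2.7}$$

For distinct nonempty orbitals $a,a'$, the operator $B(a,a')^*B(a,a')$ is twice their singlet projection if both are singly occupied, and is at least $1$ otherwise. So it dominates the singlet projection of the associated qubits. The same holds with the qubit $0$ in place of one orbital.

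Fix an even Schwartz function $\mathsf k\ge0$ on $\mathbb R^2$, positive on $[-3,3]^2$, with $\hat{\mathsf k}(0)=1$ and $\hat{\mathsf k}$ supported in the unit disc. For $\varrho\ge H$ let $\kappa_b^\varrho(x)=(H/\varrho)^2\mathsf k((x-z_b)/\varrho)$. By Poisson summation, $\sum_b\kappa^\varrho_b=1$.

Let $s_b(u)$ be the average of $s(u,a)$ over $a\in b$. Define
$$v_\Phi(z)=\sum_b\kappa_b^H(z)\Big[\ell\,s_b(\mathbf 1_z)+\operatorname*{avg}_{a,a'\in b}s(a,a')+\|Z_b\Phi\|^2\Big],\qquad V=\operatorname*{avg}_zv_\Psi(z).$$
Let $\mathfrak m(b)$ be the average of $\|P_{\alpha\beta}\Psi\|^2$ over $\alpha$ in the block at the origin and $\beta$ in $b$. By (2.7), $\mathfrak m^{1/2}$ is subadditive. Put
$$S=\sup_b\langle z_b/\ell\rangle^{-2}\mathfrak m(b),\qquad Q=K+V+S+E<\infty.$$

Our goal is to prove $Q=0$. A term $\lesssim\ell^{-c}Q$ is called *negligible*. Since $\alpha_0$ is chosen last, such a term stays negligible after multiplication by the powers of $D$ that occur. We omit negligible terms from displays.

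**Lemma 2.3.** *Let $Q'=K+V+S$. Then $\operatorname{avg}_{z\in b'}s_b(\mathbf 1_z)\lesssim\langle(z_b-z_{b'})/\ell\rangle^2Q'/\ell$. If $u,v$ have symbols of height $1$ and scale $\ell$, then*
$$s_\Psi(u,v_r)\lesssim\langle r/\ell\rangle^2\big(\|u\|^2/\ell+\|v\|^2/\ell+\|u\|^2\|v\|^2\big)Q'.$$

*Proof.* We first claim that $\operatorname{avg}_{a\in b,a'\in b'}s(a,a')\le C\mathfrak m(b'-b)+CV$. If both blocks are present, $B(a,a')^*B(a,a')$ is bounded by a constant times the singlet projection of $a,a'$ plus the indicators of double occupancy. Apply (2.7) to the former, through ordinary qubits of $b$ and $b'$. Bound the latter by $B^*B$ for pairs within one block. This proves the claim.

Now split $\mathbf 1_z=\psi^1_z+(\mathbf 1_z-\psi^1_z)$. Apply Lemma 2.1 with the cell $b'$ to the first term, and Lemma 2.2 to the second. This gives the first bound.

For the second bound, average $s(u_y,v_{y+r})$ over $|y|\le\ell$. Apply Lemma 2.1 with the block at the origin, then (2.3) and the first bound. ∎

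The next estimate is the source of all alignment.

**Lemma 2.4.** *Let $\psi=\psi^\Lambda$ with $1\le\Lambda\le\Lambda_3$. If $|h_1h_2|$, $|h_1x_2|$ and $|x_1h_2|$ are at most $\nu\ell/\Lambda$, with $\nu\ge1$, then*
$$s_\Psi\big(\psi_{(h_1,x_2)}-\psi_{(0,x_2)},\ \psi_{(x_1,h_2)}-\psi_{(x_1,0)}\big)\lesssim\nu^4Q/\Lambda\ell^2.$$

*Proof.* Take the mixed difference of $z\mapsto B(\psi_z,\psi_z)$ over the rectangle with corners $0$ and $(h_1,h_2)$. It equals $2B(\psi_{(h_1,0)}-\psi_0,\psi_{(0,h_2)}-\psi_0)$ plus a few terms $B(u,\psi_r)$, where $u$ is the mixed difference of $\psi_z$. The displacements $x_1,x_2$ produce further terms of this form. The terms $B(\psi_z,\psi_z)$ are bounded by Lemma 2.2.

Each $u$ is a sum of at most $\nu\ell/\Lambda$ translates of $\nabla_1\nabla_2\psi$, whose symbol is $O(\epsilon_0^{1/2})$. We have $n(\nabla_1\nabla_2(\psi-\psi^1))\lesssim K/\ell^3$. The symbol of $\nabla_1\nabla_2\psi^1$ has height $C/\ell$ and scale $\ell$. So Lemma 2.3 gives $s(\nabla_1\nabla_2\psi,\psi_r)\lesssim\langle r/\ell\rangle^2\Lambda Q/\ell^4$. Multiply by $(\nu\ell/\Lambda)^2$. ∎

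### 2.4 Localization

Put $L_*=\Lambda_2\ell$ and $N_0=\ell\Lambda_2^{-30}$. Let $N_*$ count the full orbitals centred within distance $\Lambda_2L_*$ of the origin that are not singly occupied. Then $\langle N_*\rangle\le C\ell\Lambda_2^4E$.

Choose smooth $\chi_g,\chi_{\rm b}$ with $\chi_g^2+\chi_{\rm b}^2=1$, with $\chi_g=1$ on $[0,1]$ and $\chi_g=0$ on $[2,\infty)$. Define the *good* and *bad* parts
$$\Psi_g=\chi_g(N_*/N_0)\Psi,\qquad\Psi_{\rm b}=\chi_{\rm b}(N_*/N_0)\Psi.$$

The probability of $N_*\ge N_0/2$ is at most $C\Lambda_2^{34}E$, and this also bounds $\|\Psi_{\rm b}\|^2$. Each $c_\sigma(u)$ is a sum of three operators of norm at most $\|u\|$, which change $N_*$ by $0,\pm1$. So for either cutoff $\chi$,
$$\|[c_\sigma(u),\chi]\Psi\|^2\le\ell^{-3/2}\|u\|^2E,\qquad\|[B(u,v),\chi]\Psi\|^2\le\ell^{-3/2}\|u\|^2\|v\|^2E,$$
$$|n_\Psi(u)-n_{\Psi_g}(u)-n_{\Psi_{\rm b}}(u)|\le\ell^{-1/2}\|u\|^2E.\tag{2.8}$$
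Consequently Lemmas 2.2–2.4 hold for $\Psi_g$ and $\Psi_{\rm b}$, up to negligible terms. Likewise, bounds on $s$ for these two vectors give bounds for $\Psi$. The qubit operators commute with $N_*$.

## 3 Local alignment of the spins

Let $\Lambda\in\{\Lambda_1,\Lambda_2\}$ and $R=\ell/\Lambda$. Tile the plane by squares $\mathsf B$ of side $R$, with centres $(x_{\mathsf B},y_{\mathsf B})$. The *columns* of $\mathsf B$ are the functions $v_1(\cdot-x)\otimes\phi_R(\cdot-y_{\mathsf B})$, with $x\in32\mathbb Z$ in the horizontal range of $\mathsf B$. The *rows* are defined symmetrically. Rows, columns and core orbitals together are orthonormal.

Given a width $X$, we form two kinds of cells.

- A *strip* consists of the columns, or the rows, in an interval of length $X$. Its threshold is $\vartheta X/\Lambda$.
- A *tile* is a subsquare of $\mathsf B$ of side $R/X$. Its cell consists of the core orbitals in its middle half, with threshold $\vartheta(R/X)^2/\ell$.

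We use $X=\Lambda^2$ for $\Psi_g$ and $X=D^{25}$ for $\Psi_{\rm b}$.

For the blocks, and for each family of strips and tiles used for $\Psi_{\rm b}$, average $\|Z\Psi_{\rm b}\|^2$ over the cells in $[0,L_*)^2$. Let $A$ be the sum of these averages.

**Proposition 3.1.** *Let $z,a,a'$ be random in $\mathsf B$, with each marginal bounded by a constant times the uniform distribution. Consider the mean of $\ell\,s_\Phi(\mathbf 1_z,a)+s_\Phi(a,a')$.*

(a) *For $\Phi=\Psi_g$ and $\mathsf B$ within distance $\Lambda_2L_*/2$ of the origin, it is $\lesssim\Lambda^{-1/5}Q$.*

(b) *For $\Phi=\Psi_{\rm b}$, its average over $\mathsf B\subset[0,L_*)^2$ is $\lesssim K+A+Q/\Lambda$.*

*Proof.* In case (a) put $\lambda=\Lambda^{1/5}$ and $\tau=\Lambda^{-3/5}Q$. In case (b) put $\lambda=1$ and $\tau=K+A+Q/\Lambda$. Let $\mathcal R$ be the cell of all rows of $\mathsf B$, with threshold $\vartheta R/2\Lambda$.

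*Step 1: crossings.* A column $e$ is a combination of the differences $\nabla_1\psi^\Lambda_z$. The coefficients have $\ell^1$ norm $O(R^{1/2})$, and decay rapidly on scale $1$ horizontally and scale $R$ vertically. Let $r$ be a row, let $z$ lie in the strip of $e$, and let $|h|\le R/X$. Lemma 2.4 and Minkowski's inequality give
$$s(e,r)\lesssim Q/\Lambda^3,\qquad s(e,\psi^\Lambda_{z+(0,h)}-\psi^\Lambda_z)\lesssim Q/\Lambda^2\ell.$$

Define the vector $Y(z)=\big((N_{\mathcal R}+t_{\mathcal R})^{-1/2}B(r,\psi_z^{\lambda^2})\Phi\big)_{r\in\mathcal R}$. Let $Z_z^C$ and $Z^R_z$ belong to the two strips through $z$. Lemmas 2.1 and 2.2 give
$$\|(1-Z^C_z)(Y(z+(0,h))-Y(z))\|^2\lesssim\frac1\ell\Big(\frac Q\Lambda+\frac K{\lambda^4}+\frac{\lambda^2Q}\Lambda\Big)\lesssim\frac\tau\ell.\tag{3.1}$$
The same holds for horizontal differences, with $Z^R_z$, on the subspace where most column strips of $\mathsf B$ are present. For this apply Lemma 2.1 twice, first with the cell of all columns and then with the row strip.

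*Step 2: absent strips.* Let $\beta_T$ and $\beta_{\mathsf B}$ be the fractions of absent strips through a tile $T$ and through $\mathsf B$. For $z\in T$ put $\mathcal Z_z=Z_z^CZ_z^R+\beta_T^2+\beta_{\mathsf B}^2$. We claim that
$$\operatorname*{avg}_z\langle Y(z),\mathcal Z_zY(z)\rangle\lesssim\tau/\ell,\qquad\|\beta_{\mathsf B}B(u,a)\Phi\|^2\lesssim\tau\|u\|^2+\ell^{-10}Q,\tag{3.2}$$
for $u$ a core orbital or a bounded combination of the $\psi_z^\lambda$. In case (b), bound $\mathcal Z_z$ linearly by the projections $Z$ and move them through the annihilation operators.

In case (a), each column $e$ has overlap $p=|\langle e,g\rangle|^2\asymp1/\Lambda$ with the nearest full orbital $g$ that has the same horizontal profile. The planes spanned by the pairs $e,g$ are mutually orthogonal.

Let $\Pi$ project onto "$g$ is not singly occupied". On the kernel of $\Pi$ the expected occupation of $e$ is at least $p$. Hence $1(e\text{ is nonempty})\ge p/4-2\Pi$, and so $\exp(-N_e)\le1-p/8+\Pi$.

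Multiply over the $M=X/32$ columns of a strip. This gives $Z\le\exp(t-pM/8+\sum\Pi)$. For small $\vartheta$ it follows that
$$Z\le e^{-c\Lambda}+2\cdot1\Big(\sum\Pi\ge pM/32\Big).$$
These inequalities for distinct strips concern orthogonal modes and may be multiplied.

The factor $e^{-c\Lambda}$ multiplies singlet amplitudes, which are $\lesssim\ell^CQ$ by Lemma 2.3. The indicator equals one for a fraction at most $C\Lambda^4N_*/\ell$ of the strips through a tile. Since $N_*\le2N_0$ on $\Psi_g$, the square of this fraction has expectation at most $C\Lambda_2^{-18}E$. The terms of $\beta_T^2$ and $\beta_{\mathsf B}^2$ in which the two strips coincide are negligible. The sum over $r$ in $Y$ costs a factor $C\Lambda$. This proves (3.2).

*Step 3: $Y$ is nearly constant on tiles.* Work in a joint eigenspace of the number operators of the strips, and suppose $\beta_T,\beta_{\mathsf B}\le\frac18$. Take a point of $T$ with at least one present strip. It is joined to any point with two present strips by two moves, each along a present strip. Average over the second point and apply (3.1).

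The remaining points make up a fraction $O(\beta_T^2)$ of $T$. They, and the eigenspaces with larger $\beta_T$ or $\beta_{\mathsf B}$, are covered by (3.2). Writing a bar for the average over $T$, we get
$$\operatorname*{avg}_z\|Y(z)-\bar Y\|^2\lesssim\tau/\ell.\tag{3.3}$$

A core orbital satisfies $a=\sum_za(z)\psi_z^{\lambda^2}$ and $\sum_za(z)=0$, and it decays rapidly on scale $\sqrt\ell$. Apply Bessel's inequality to the orbitals at distance at least $\ell^{3/4}$ from the boundary of their tile. The other orbitals and the tails are negligible, by Lemma 2.3. Since there are $cR^2/\ell$ core orbitals in $\mathsf B$, (3.3) gives $\operatorname{avg}_as^{\mathcal R}(a)\lesssim\tau$.

Lemma 2.1 and (3.2) now show that the mean of $s(a,a')$ is $\lesssim\tau$. With Lemma 2.2, they also give in the mean
$$s(\psi_z^\lambda-\bar\psi^\lambda,a)\lesssim(\lambda\tau+K/\lambda^2)/\ell.\tag{3.4}$$

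*Step 4: the constant mode.* Let $\Xi=B(\bar\psi^\lambda,a)\Phi$. By Bessel's inequality, $\sum_{z\in T}\|c(\psi^\lambda_z)\Xi\|^2\ge\frac12\langle\Xi,N_T\Xi\rangle-\ell^{-10}\|\Xi\|^2$. By (2.5),
$$c_\sigma(\psi_z^\lambda)\Xi=-\tfrac12c_\sigma(a)B(\psi^\lambda_z,\psi^\lambda_z)\Phi-c_\sigma(\psi_z^\lambda)B(\psi^\lambda_z-\bar\psi^\lambda,a)\Phi.$$
Therefore
$$\|\Xi\|^2\lesssim\ell\operatorname*{avg}_{z\in T}s(\psi^\lambda_z,\psi^\lambda_z)+\lambda\operatorname*{avg}_{z\in T}s(\psi^\lambda_z-\bar\psi^\lambda,a)+\frac\lambda\ell\|Z_T\Phi\|^2.$$
The last term vanishes in case (a), because a tile has many more than $N_0$ core orbitals. In case (b) it is bounded using $A$. With (3.4) and Lemma 2.2, the mean of $\ell\,s(\mathbf 1_z,a)$ is $\lesssim K/\lambda+\lambda^2\tau$. This is the assertion. ∎

Take $\Lambda=\Lambda_2$. In $v_\Phi(z)$, the blocks outside the square $\mathsf B$ containing $z$ contribute $\lesssim(H/R)Q$ on average, by Lemma 2.3. No block within distance $\Lambda_2L_*/2$ of the origin is absent in $\Psi_g$. Hence
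$$\operatorname*{avg}_{z\in\mathsf B}v_{\Psi_g}(z)\lesssim\Lambda_2^{-1/5}Q\quad\text{for }\mathsf B\text{ as in (a)},\qquad V\lesssim K+A+\Lambda_2^{-1/5}Q.\tag{3.5}$$
Let $S_1$ be the average of $\mathfrak m(b-b')$ over the blocks in a square of side $\ell/\Lambda_1$. Taking $\Lambda=\Lambda_1$ gives
$$S_1\lesssim K+A+\Lambda_1^{-1/5}Q.\tag{3.6}$$

## 4 An improved Pauli principle

### 4.1 Decomposition of the Fermi sea

Write $w=\sum_mm^2$, using smooth partitions of unity. Each real symbol $m$ has a *shell* $j\ge0$ and a *class* $i$. It has scale $L_j=2^j\ell$ and height $C(2^{-j}\mu)^{1/2}$, and it is supported where $w\asymp2^{-j}\mu$ in the $i$-th rectangle (2.1). There are boundedly many symbols for each pair $(i,j)$.

We arrange the following, by first subtracting from $w$ the squares of the special symbols in (ii)–(iv).

(i) Each $m$ is either *central*, meaning that $j=0$ and $m$ has scale $\sqrt\ell$, or is supported at distance $c/\sqrt\ell$ from $\operatorname{supp}\hat g^0$.

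(ii) The list contains $c(\mu/\ell)^{1/2}\hat g$ for $g=g^C,g^R,g^0$.

(iii) For each $j\ge1$ it contains four *sector symbols*, with $\int m^2\ge c4^{-j}\mu/\ell$. They are supported where $w\le2^{-j}\mu$, in $\{\pm k_1>0,\ \frac14\le k_2\le\frac12\}$ and in the mirror images of these sets in the diagonal. Their supports have measure at most $C2^{-j}/\ell$.

(iv) It contains three *test symbols*. One is $\zeta^C=c_1\sqrt\mu\,\hat\phi(64(k_1-\frac38))\chi_0(\epsilon/\mu)$, where $\chi_0=1$ below $1-2\eta_0$ and $\chi_0=0$ above $1-\eta_0$. The others are its mirror image $\zeta^R$ and $\zeta^0=c_1\sqrt\mu\prod_{r=1,2}\hat\phi(64(\sqrt\ell\,k_r-\frac38))$. The constants $\eta_0$ and then $c_1$ are small.

(v) All but boundedly many classes contain a further symbol with $j=0$ and $\int m^2\ge c\mu/\ell$.

Let $f$ be the kernel of $m$, and put $G_m=\ell^3(n_\Psi(f)-\|f\|^2)$. Then $G=\sum G_m$.

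### 4.2 The bound in one shell

Let $m$ be any symbol of scale $L\ge\ell$ with $|\mathrm{supp}\,m|\le\Sigma$, where $\Sigma\ge1/L$. Let $\max(H,L^{0.99})\le\varrho\le L$. Assume that the $3/\varrho$-neighbourhood of $\operatorname{supp}m$ misses $\operatorname{supp}\hat g^0$. Let $\tilde f$ have a bounded symbol that equals $1$ on the $1/\varrho$-neighbourhood of $\operatorname{supp}m$.

For an ordinary qubit $\alpha$ in block $b$, put $p_\alpha=\kappa_b^\varrho/n_0$. Then $\sum_\alpha p_\alpha=1$ and $p_\alpha\le L^{-0.9}$. Fix an anchor $*$ and define
$$\pi(x)=\sum_\alpha p_\alpha(x)P_{0\alpha},\qquad P(x)=\sum_\alpha p_\alpha(x)P_{\alpha*},\qquad\Theta_y=\sum_{\alpha,\sigma}c_\sigma(f_yp_\alpha)^*\,\langle\sigma|_*\,F_{\alpha*}.$$
The operator $\Theta_y$ creates an electron in $f_y$ whose spin follows the local reference spins.

For a square $\square$ of side $L$ and centre $z$, let $\omega(x)=\langle(x-z)/L\rangle^{-10}$ and
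$$\mathcal S=\|m\|^2L^2\Sigma\,\sup_x\frac{\langle\Phi,P(x)\Phi\rangle}{\langle(x-z)/L\rangle^2},\qquad\mathcal V=\|m\|^2\sum_x\omega(x)\|\pi(x)^{1/2}c(\tilde f_x)\Phi\|^2.$$

**Proposition 4.1.** *For every $\Phi$ and $L^{-1/4}\le\eta\le1$,*
$$\sum_{y\in\square}\big(n_\Phi(f_y)-\|f\|^2\|\Phi\|^2+\|\Theta_y\Phi\|^2\big)\le C(\eta\mathcal S+\mathcal V/\eta),\qquad\sum_{y\in\square}\|P_{0*}c(f_y)\Phi\|^2\le C(\mathcal S+\mathcal V).$$

*Proof.* Put $u_{y\alpha}=c(f_yp_\alpha)\Phi$, $u_y=c(f_y)\Phi$ and $T_y=\sum_\alpha F_{0\alpha}u_{y\alpha}$. Then $u_y=T_y+2r_y$, where $r_y=\sum_xf_y(x)\pi(x)c(\tilde f_x)\Phi$. By (2.3),
$$\sum_y\|r_y\|^2+\sum_{y,\alpha}\|P_{0\alpha}u_{y\alpha}\|^2\le C\mathcal V.\tag{4.1}$$

*Step 1: the component parallel to the anchor.* Let $F(x)=1-2P(x)$. The anticommutation relations give
$$\|\Theta_y\Phi\|^2=\sum_x|f_y(x)|^2\|F(x)\Phi\|^2-\sum_{\alpha,\beta}\langle u_{y\beta},F_{\alpha*}F_{0*}F_{\beta*}u_{y\alpha}\rangle.$$
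For $\alpha\ne\beta$ we have the identity of permutations $F_{\alpha*}F_{0*}F_{\beta*}=F_{0\beta}F_{0*}F_{0\alpha}$. For $\alpha=\beta$ its two sides are $F_{0\alpha}$ and $F_{\alpha*}$. Hence
$$\|\Theta_y\Phi\|^2+\|T_y\|^2\le\sum_x|f_y(x)|^2\|F(x)\Phi\|^2+2\|P_{0*}T_y\|^2+2\sum_\alpha\|P_{0\alpha}u_{y\alpha}\|^2.\tag{4.2}$$

*Step 2: the antiparallel component.* We have
$$P_{0*}T_y=\sum_{x,\sigma}f_y(x)c_{x\sigma}Y_\sigma(x),\qquad Y_\sigma(x)=P_{0*}(1-2\pi(x))\,|\sigma\rangle\otimes\Phi.$$
Take the trace over the qubit $0$, using $\mathrm{tr}_0F_{0\alpha}F_{0\beta}=F_{\alpha\beta}$ for $\alpha\neq\beta$ and the identity of Step 1. This gives
$$2\|Y(x)\|^2+\|F(x)\Phi\|^2=\sum_{\alpha\ne\beta}p_\alpha p_\beta\langle\Phi,F_{\alpha\beta}\Phi\rangle+\sum_\alpha p_\alpha^2\langle\Phi,(1+4P_{\alpha*})\Phi\rangle.$$
Therefore
$$2\|Y(x)\|^2+\|F(x)\Phi\|^2\le\|\Phi\|^2+4L^{-0.9}\langle\Phi,P(x)\Phi\rangle.\tag{4.3}$$
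Since $1-F(x)^2\le4P(x)$, also $\|Y(x)\|^2\le C\langle\Phi,P(x)\Phi\rangle$. We claim that
$$\sum_y\|P_{0*}T_y\|^2\le\sum_{y,x}|f_y(x)|^2\|Y(x)\|^2+CL^{-1/4}\mathcal S.\tag{4.4}$$

The function $Y$ has frequencies at most $1/\varrho$. So $Y(x)=\sum_{\nu\in\mathbb Z^2}\mathsf s_\nu(x)Y(\varrho\nu)$, where $\mathsf s_\nu(x)=\mathsf s(x/\varrho-\nu)$ for a fixed Schwartz function $\mathsf s$. The terms with $|\varrho\nu-z|>L^{1.01}$ change either side of (4.4) by $O(L^{-1}\mathcal S)$, by rapid decay.

There remain $M\le CL^{0.04}$ indices $\mathsf a=(\nu,\sigma)$. Put $d_{y\mathsf a}=c_\sigma(f_y\mathsf s_\nu)$ and $W_{\mathsf{ab}}=\sum_{y\in\square}d_{y\mathsf a}d_{y\mathsf b}^*$. This is a positive matrix of operators. Anticommuting once, we find that the left side of (4.4) equals the main term minus $\sum\langle Y_{\mathsf a},W_{\mathsf{ba}}Y_{\mathsf b}\rangle$.

Up to a constant, each $W_{\mathsf{ab}}$ is the second quantization of an operator with norm at most $C\|m\|^2$ and trace norm at most $C\|m\|^2L^2\Sigma$. So the commutators of the entries are bounded by $C\|m\|^4L^2\Sigma$. By Lemma A.1, the error in (4.4) is at most $CM^3L^{0.02}(L^2\Sigma)^{-1/2}\mathcal S$. This proves (4.4).

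Together with (4.1), the bound (4.4) gives the second assertion. With (4.2) and (4.3) it gives
$$\sum_y\big(\|\Theta_y\Phi\|^2+\|T_y\|^2-\|f\|^2\|\Phi\|^2\big)\le CL^{-1/4}\mathcal S+C\mathcal V.$$

*Step 3: the cross term.* We have $\|u_y\|^2\le\|T_y\|^2+4\,\mathrm{Re}\langle r_y,u_y\rangle$. Put $\Xi(x)=\sum_{y\in\square}\overline{f_y(x)}u_y$. By Cauchy–Schwarz,
$$\Big|\sum_y\langle r_y,u_y\rangle\Big|^2\le\|m\|^{-2}\mathcal V\sum_x\omega(x)^{-1}\|\pi(x)^{1/2}\Xi(x)\|^2.$$
By (2.7), $\pi(x)\le2P_{0*}+2P(x)$. The term $P_{0*}$ contributes at most $C\|m\|^2(\mathcal S+\mathcal V)$ to the last sum, by (2.3) and the second assertion.

For the other term, note that $\Xi(x)=c(w_x)\Phi$ with $w_x=\sum_y\overline{f_y(x)}f_y$, and that $c(w_x)$ commutes with $P(x)$. So it contributes at most $2\sum_x\omega(x)^{-1}\|w_x\|^2\langle\Phi,P(x)\Phi\rangle\le C\|m\|^2\mathcal S$, again by (2.3). The cross term is thus at most $C(\eta\mathcal S+\mathcal V/\eta)$. ∎

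### 4.3 Summing over shells

Let $\varphi_j$ be a probability weight on $\mathbb Z^2$ that is constant on squares of side $L_j$ and comparable to $L_j^{-2}\langle y/L_j\rangle^{-10}$. Let $j_*=\log_2\Lambda_2$ and $\varphi=\varphi_{j_*}$.

For $j\le J/200$ we use $\varrho=H$ and $\tilde f=\mathbf 1_0$. For larger $j$ we use $\varrho=L_{j'}$, where $j'=j-\lfloor j/200\rfloor$.

For noncentral $m$ in shell $j$, let $I_m=\ell^3\sum_y\varphi_j(y)\|\Theta_y\Psi\|^2$, averaged over the anchors of the block at the origin. For central $m$, let $I_m=0$.

**Lemma 4.2.** *For $\ell^{-1/4}\le\eta\le1$,*
$$G_m+I_m\lesssim\begin{cases}\eta Q+\eta^{-1}2^{-j}(V+K)&j\le J/200,\\2^{-j/500}Q&j>J/200.\end{cases}$$
*For $j\le j_*$,*
$$\ell^3\sum_y\varphi(y)\big(n_{\Psi_g}(f_y)-\|f\|^2\|\Psi_g\|^2\big)\lesssim\Lambda_2^{-1/10}Q.$$

*Proof.* Let $m$ be noncentral. By (2.2) we may take $\Sigma=C2^{-j}(J+j)/\ell$. Average over the anchors of a block near $\square$. By (2.7), the supremum in $\mathcal S$ is then at most $C4^jQ$. So $\ell^3L_j^{-2}\mathcal S\lesssim(1+j)Q$. For a distant anchor this bound grows only quadratically in the distance, and is summable against $\varphi_j$.

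For $\varrho=H$,
$$\|\pi(x)^{1/2}c(\mathbf 1_x)\Phi\|^2\le C\sum_b\kappa_b^H(x)\big(s_b(\mathbf 1_x)+\|Z_bc(\mathbf 1_x)\Phi\|^2\big).$$
For $\Phi=\Psi$ the average of the right side is $\lesssim(V+K)/\ell$, as one sees by splitting off $\psi_x^1$. Proposition 4.1 now gives the case $j\le J/200$.

For $\Phi=\Psi_g$, use (3.5) and $\eta=\Lambda_2^{-1/10}$. Beyond distance $\Lambda_2L_*/4$ the weights have total mass $O(\Lambda_2^{-8})$, and there the bound for $\Psi$ suffices. This gives the last assertion.

For $j\ge J/400$, let $\tilde m_j$ be a smooth cutoff of scale $L_j$. Choose it supported in $\{|\epsilon-\mu|\le C2^{-j}\mu\}$ and equal to $1$ on the $1/L_j$-neighbourhood of $\{|\epsilon-\mu|\le2^{-j}\mu\}$. Let $V_j$ be the average over $x$ of $\|\pi(x)^{1/2}c(\tilde f_x)\Psi\|^2$, formed with $\tilde m_j$ and $\varrho=L_j$.

Use $\pi\le2P_{0*}+2P$, and apply the second assertion of Proposition 4.1 to the symbol $\tilde m_j$. This gives
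$$V_j\le C2^j(J+j)Q/\ell+CV_{j'}\qquad(j>J/200).$$
For $j\le J/200$ the same bound holds with $V_{j'}$ replaced by a term $\lesssim Q/\ell$. Since $2^{j-j'}$ is large, induction gives $V_j\lesssim2^j(J+j)Q/\ell$. For $m$ in shell $j>J/200$, apply Proposition 4.1 with $\tilde m_{j'}$ and $\eta=2^{-j/400}$.

Finally let $m$ be central, and let $y\in b$. By Lemma 2.1,
$$n(f_y)-\|f\|^2\|\Phi\|^2\le\frac{s(f_y,f_y)}{4\|f\|^2}\le Cs_b(f_y)+C\|f\|^2\|Z_b\Phi\|^2.$$
The function $f$ decays rapidly on scale $\sqrt\ell\ll H$. So, up to negligible tails, $\sum_{y\in b}s_b(f_y)\le C\mu\sum_z\kappa^H_b(z)s_b(\mathbf 1_z)$. Both assertions follow from the definition of $v_\Phi$ and (3.5). ∎

### 4.4 Spin stiffness

A twist of the reference spins must produce either holes in the Fermi sea or particles outside it.

**Proposition 4.3.** $S\lesssim\Lambda_1^2\big(K+\sum_mI_m\big)+S_1$.

*Proof.* Let $p(b)=(H/\ell)^2\mathsf k(z_b/\ell)$. Subadditivity of $\mathfrak m^{1/2}$ gives
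$$S\le C\sum_bp(b)\mathfrak m(b),\qquad\mathfrak m(b)\le C\langle\Lambda_1z_b/\ell\rangle^2S_1.$$
The Fourier series of $p$ is $\hat{\mathsf k}(\ell q)$, and $1-\hat{\mathsf k}(\ell q)\asymp\min(1,\ell^2|q|^2)$. Write
$$1-\hat{\mathsf k}(\ell q)=1-\chi(q)^2+\sum_u|\hat u(q)|^2,$$
where $\chi$ is a smooth cutoff to $|q|\le\Lambda_1/\ell$.

Each $\hat u$ has, for some $j\ge1$, scale $L_j$, height $C2^{-j}$ and support of diameter $C/L_j$. Its support lies in $\{|q|\ge C_1/L_j\}$, with $C_1$ a large constant, and in one of the cones $\{\pm q_r\ge|q|/2\}$. For each $j\ge2$ there are boundedly many $u$, and they have $|q|\le C/L_j$. For $j=1$ there are $O(\Lambda_1^2)$ of them.

Regard $u$ as a function on the blocks, with Fourier series $\hat u$. Its sum is zero. We obtain
$$\sum_bp(b)\mathfrak m(b)\le CS_1-\sum_u\sum_{b,b'}\overline{u(b)}u(b')\mathfrak m(b'-b).$$

Let $F(u)=\sum_bu(b)\operatorname{avg}_{\alpha\in b}F_{\alpha*}$. For $\alpha\ne\beta$ we have $2(P_{\alpha*}P_{\beta*}+P_{\beta*}P_{\alpha*})=P_{\alpha*}+P_{\beta*}-P_{\alpha\beta}$. Applying this to the real and imaginary parts of $u$ gives
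$$-\sum_{b,b'}\overline{u(b)}u(b')\mathfrak m(b'-b)\le\|F(u)\Psi\|^2+\|F(\bar u)\Psi\|^2.$$

Suppose the cone of $u$ is $q_1\ge|q|/2$; the other cases, and $\bar u$, are symmetric. Let $m$ be the sector symbol of shell $j$ with $k_1>0$. Let $\tilde u$ be the function on $\mathbb Z^2$ with symbol $\hat u(q)/\hat{\mathsf k}(\varrho q)$. Then $\sum_x\tilde u(x)\kappa_b^\varrho(x)=u(b)$. Put $g_y=\tilde uf_y$. We have
$$\sum_y\big(c_\sigma(g_y)\Theta_y+\Theta_yc_\sigma(g_y)\big)=\|f\|^2\langle\sigma|_*F(u).\tag{4.5}$$

On the support of $m$ we have $k_1\asymp1/\ell$. So the momenta of $g_y$ satisfy $\epsilon-\mu\ge2^{-j}\mu$, and $\epsilon-\mu\le C2^{-j}\mu$ if $j\ge2$. Let $K_j$ be $\ell^3\int(\epsilon-\mu)n\,dk$ over this range of momenta. Then $\sum_jK_j\le CK$.

Integration by parts gives $|\hat g_y|\le C_N\|m\|2^{-j}L_j^{-2}\langle y/L_j\rangle^{-N}$. Hence
$$\sum_yn(g_y)^{1/2}\le C2^{-j}(K_j/\ell^3)^{1/2}.$$
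By (2.3) and Cauchy–Schwarz,
$$\sum_y\|g_y\|\,\|\Theta_y\Psi\|\le C2^{-j}\|f\|(I_m/\ell^3)^{1/2},$$
where $\|\Theta_y\Psi\|^2$ is averaged over anchors.

Finally, $\|\Theta_y\|\le C\|f\|$. To see this, expand $F_{\alpha*}$ in Pauli matrices. For each component the matrices of the qubits $\alpha$ commute, so they can be replaced by numbers $\pm1$.

Since $\ell^3\|f\|^2\ge c4^{-j}$, (4.5) gives $\|F(u)\Psi\|^2\le C(I_m+K_j)$ on average over anchors. Sum over $u$. ∎

## 5 Regions with many holes

### 5.1 A semiclassical bound

In the bad part $\Psi_{\rm b}$ we can afford errors proportional to $\|\Psi_{\rm b}\|^2\le C\Lambda_2^{34}E$. This allows a Hartree approximation.

**Proposition 5.1.**
$$\ell^3\sum_{m:\,j\le j_*}\sum_y\varphi(y)\big(n_{\Psi_{\rm b}}(f_y)-\|f\|^2\|\Psi_{\rm b}\|^2\big)\le\tfrac14K-cA+\Lambda_2^{-1}Q.$$

*Proof.* Let $\psi=\psi^{\Lambda_3}$. Call two classes $i>i'$ *separated* if $2^{i-i'}\ge D^{40}$. For each separated pair define
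$$\psi^R_z=\psi_z-\operatorname*{avg}_{0\le h<D^3\ell2^{-i}}\psi_{z+(0,h)},\qquad\psi^C_z=\psi_z-\operatorname*{avg}_{0\le h<D^32^{i'}}\psi_{z+(h,0)}.$$
Tile the region $|z|\le DL_*$ by rectangles of width $2^iD^{-7}$ and height $\ell2^{-i'}D^{-7}$. For $z,z'$ in one rectangle, Lemma 2.4 gives
$$s_{\Psi_{\rm b}}(\psi_z^R,\psi^C_{z'})\lesssim Q/\Lambda_3\ell^2.\tag{5.1}$$

*Step 1: measurement.* Apply Lemma A.2 with $\theta=D^{-12}$ to the following observables:

- the Hermitian components of $\sum_zc_\sigma(\psi^R_z)^*c_{\sigma'}(\psi^R_z)$, and of the same sum with $\psi^C$, for each rectangle;
- the number operators of the cells that enter $A$.

Their one-body trace norms are $\lesssim T$. Here $T$ is $\Lambda_3/\ell$ times the area of the rectangle, or the number of orbitals in the cell. In all cases $T\ge\theta^{-2}$.

We obtain a family of unit vectors $\Phi_\xi$ and a measure $\mathbb E$ of total mass $\|\Psi_{\rm b}\|^2$. The variance of each observable in $\Phi_\xi$ has $\mathbb E$-integral $\lesssim\theta^2T^2\|\Psi_{\rm b}\|^2$.

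Expectations in this mixture are those of $\Psi_{\rm b}$, averaged over one-body unitaries. These unitaries are within $\lesssim\theta$ of the identity, and act trivially on momenta outside $\operatorname{supp}\hat\psi$. So they move a function with bounded symbol by $\lesssim\theta(\Lambda_3/\ell)^{1/2}$.

We may therefore replace $\Psi_{\rm b}$ by the mixture in the assertion, in (5.1) and in Lemma 2.2. The errors made in this and the following steps contribute $\lesssim D^{-1/2}(\|\Psi_{\rm b}\|^2+Q)$ to the assertion, which is less than $\Lambda_2^{-1}Q$.

*Step 2: local spin spaces.* Fix $\xi$ and a rectangle. Let $\mathsf M^R$ be the reduced density matrix of $c(\psi_z^R)\Phi_\xi$ on $\mathbb C^2$, averaged over $z$. Define $\mathsf M^C$ in the same way. By normal ordering and the variance bound, the average of $s(\psi^R_z,\psi^C_{z'})$ equals
$$\operatorname{tr}\mathsf M^R\operatorname{tr}\mathsf M^C-\operatorname{tr}\mathsf M^R\mathsf M^C,$$
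up to an error whose $\mathbb E$-integral is $\lesssim\theta\Lambda_3^2\ell^{-2}\|\Psi_{\rm b}\|^2$.

Let $\Pi^R,\Pi^C$ be the spectral projections of $\mathsf M^R,\mathsf M^C$ onto eigenvalues above $1/D\ell$. Call the rectangle *exceptional* if one of them has rank two and the other is nonzero. In that case the displayed expression is at least $(D\ell)^{-2}$. By (5.1), this event has measure $\lesssim D^{-2}(Q+\|\Psi_{\rm b}\|^2)$.

Outside the tiled region we set the projections equal to $1$ and call all points exceptional. These points have $\varphi$-weight $O(D^{-8})$.

For a class $i$ and a point $z$, collect one projection for each class separated from $i$. Take $\Pi^R$ if $i$ is the larger class of the pair, and $\Pi^C$ otherwise. Let $\Pi_i(z)$ be their product in a fixed order, and let $r_i(z)$ be the least of their ranks.

If $z$ lies in no exceptional rectangle, then
$$r_i(z)=2\ \text{ implies }\ r_{i'}(z)=0\ \text{ for every }i'\text{ separated from }i.\tag{5.2}$$

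*Step 3: poor cells.* Call a cell entering $A$ *poor* if its mean occupation in $\Phi_\xi$ is at most $8t$. The unitaries of Step 1 change its number operator by $\lesssim\theta\Lambda_2t$ in norm. For self-adjoint $N,N'$ one has $\|1(N\le2t)\,1(N'>4t)\|\le\|N-N'\|/2t$. With Chebyshev's inequality this gives
$$\|Z\Psi_{\rm b}\|^2\le2\,\mathbb E\,1(\text{poor})+D^{-1}\|\Psi_{\rm b}\|^2.$$

Let $\mathcal P^C$ be the union of the middle halves of the poor column strips. Define $\mathcal P^R$ likewise for row strips, and $\mathcal P^0$ for tiles and blocks. For all other symbols put $\mathcal P=\emptyset$.

Let $m=\zeta^C$, and let $y$ lie in the middle half of a poor strip of $\mathsf B$. Compare $f_y/(c_1\sqrt\mu)$ with the function $u_y$ whose symbol is $\hat\phi(64(k_1-\frac38))\hat\phi(Rk_2)$, centred at $(y_1,y_{\mathsf B})$.

The function $u_y$ lies in the span of the columns of the strip, up to a rapidly decreasing tail. So the average of $n(u_y)$ over such $y$ is at most $C\vartheta/\ell$. The difference between the two functions has three parts in momentum space.

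- Where $\epsilon\le(1-2\eta_0)\mu$, its symbol is $O(1/\Lambda)$.
- The set $|\epsilon-\mu|\le2\eta_0\mu$ meets its support in measure at most $C\eta_0/\ell$.
- The remaining part has $n_\Psi\le CK/\eta_0\ell$.

On the other hand $\|f\|^2\ge cc_1^2\mu/\ell$. Choose $\vartheta$ and $\eta_0$ small, and then $c_1$. The terms with $y\in\mathcal P^C$ are then on average at most $-\frac12\|f\|^2$, apart from a total contribution of at most $K/12$ to the assertion.

The same holds for $\zeta^R$. For $\zeta^0$, the function $f_y$ itself lies in the span of the core orbitals of the cell, up to a tail. Altogether, the terms with $y\in\mathcal P$ contribute at most $\frac14K-cA$.

*Step 4: the other terms.* Let $m$ have class $i$. We compare $c(f_y)\Phi_\xi$ with $\sum_zf_y(z)\Pi_i(z)c(\mathbf 1_z)\Phi_\xi$. By telescoping, the difference is a sum of at most $J$ terms $\sum_zf_y(z)\mathsf A(z)c(\mathbf 1_z)\Phi_\xi$. In each of them $\mathsf A$ is a contraction times $1-\Pi^R$ or $1-\Pi^C$.

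In the first case, write $\mathbf 1_z=\psi^R_z+(\mathbf 1_z-\psi_z)+\operatorname{avg}_h\psi_{z+(0,h)}$. We bound the $\varphi$-averaged squared norms of the three contributions.

The first is at most $C\mu/D\ell$, by (2.3) and the definition of $\Pi^R$. The second has $\mathbb E$-integral $\lesssim\mu(Q+\|\Psi_{\rm b}\|^2)/\Lambda_3^2\ell$, by (2.3) and Lemma 2.2.

For the third, let $\mathsf S(k_2)$ be the symbol of the average over $h$. Then $\int|\mathsf S|^2dk_2=2^i/D^3\ell$, while $|k_1|\le C2^{-i}$ on $\operatorname{supp}m$. Bound the annihilation operators by their norms and use Plancherel's theorem. The result is at most
$$\frac C{L_*^2}\iint m(k)^2\,\|\hat{\mathsf A}(q)\|^2\,|\mathsf S(k_2+q_2)|^2\,dk\,dq\le\frac{C\mu}{L_*^2D^3\ell}\sum_z\|\mathsf A(z)\|^2\le\frac{C\mu}{D\ell}.$$
The case of $\Pi^C$ is symmetric.

Each of the two components of $\sum_zf_y(z)\Pi_i(z)c(\mathbf 1_z)$ is an annihilation operator. So this operator has squared norm at most $\sum_z|f_y(z)|^2r_i(z)$. Up to the admissible error, the terms with $y\notin\mathcal P$ are therefore bounded by
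$$\ell^3\,\mathbb E\sum_z\sum_mW_m(z)\big(r_{i(m)}(z)-1\big),\qquad W_m(z)=\sum_{y\notin\mathcal P}\varphi(y)|f_y(z)|^2.$$

By (2.3), the sum of $W_m(z)$ over one class is at most $C\varphi(z)\mu/\ell$. By (v), for all but boundedly many classes it is at least $c\varphi(z)\mu/\ell$. The exceptional points contribute an admissible error.

At any other point the inner sum is nonpositive. This is clear if all $r_i\le1$. If some $r_i=2$, then (5.2) shows that all but $O(\alpha_0J)$ classes have rank zero. For small $\alpha_0$ their negative contribution dominates. ∎

### 5.2 The proof of Theorem 1.1

By (2.4), $\sum G_m\ge0$. Hence $\sum I_m\le\sum(G_m+I_m)$. Also, $-G_m$ for any one symbol is at most the sum of the other $G_{m'}$. Apply this to the symbols in (ii), and use Lemma 4.2 with $\eta=\Lambda_1^{-3}$. We get
$$\sum_mI_m+\sum_g(1-n(g))\lesssim\Lambda_1^{-3}Q+\Lambda_1^3(V+K).$$

By Lemma 2.3, $s(g,g)\lesssim K+V+S$. Combine these bounds with (2.6), Proposition 4.3, (3.5) and (3.6):
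$$Q\lesssim\Lambda_1^5(K+A)+\big(\Lambda_1^{-1/5}+\Lambda_1^5\Lambda_2^{-1/5}\big)Q.$$
For large $\ell$ the last term can be absorbed, so
$$Q\lesssim\Lambda_1^5(K+A).\tag{5.3}$$

Now bound $G$ a second time. By Lemma 4.2 with $\eta=\Lambda_2^{-1/2}$, the shells $j>j_*$ contribute $\lesssim\Lambda_2^{-1/2}Q$.

For $j\le j_*$, translation invariance gives $G_m=\ell^3\sum_y\varphi(y)(n_\Psi(f_y)-\|f\|^2)$. Split $\Psi$ by (2.8). Apply Lemma 4.2 to $\Psi_g$ and Proposition 5.1 to $\Psi_{\rm b}$. With (2.4) this gives
$$K\le G\le\tfrac14K-cA+CJ^C\Lambda_2^{-1/10}Q.$$
Thus $K+A\lesssim\Lambda_1^{-10}Q$, and (5.3) yields $Q\lesssim\Lambda_1^{-5}Q$. Since $Q$ is finite, $Q=0$ when $\mu$ is small enough.

By Lemma 2.3, $B(u,v)\Psi=0$ for all $u,v$. In particular no orbital is doubly occupied, so $n(k)\le1$. Now $G\ge0$ forces $n=1$ in the Fermi sea, and $K=0$ forces $n=0$ outside it.

Choose an orthonormal basis of the functions with momenta in the Fermi sea. Each basis orbital is singly occupied, and every orbital orthogonal to them is empty. The state is therefore determined by a state of infinitely many spins, in which no pair has a singlet component.

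Such a state is permutation invariant. By the quantum de Finetti theorem [HM], it is a mixture of product states $\mathsf r^{\otimes\infty}$. The singlet probability $\frac12(1-\operatorname{tr}\mathsf r^2)$ vanishes, so almost every $\mathsf r$ is pure. The ground state is thus a mixture of the $\omega_{\mathbf n}$. All these mixtures have the same energy, which proves statement 1.

Statement 2 follows from Wick's rule. Statement 3 follows because the term $\mu N$ is constant at fixed density. ∎

## A Nearly commuting operators

**Lemma A.1.** *Let $W=(W_{ab})\ge0$ be an $M\times M$ matrix of bounded operators with $\|[W_{ab},W_{cd}]\|\le\kappa$. Then the transposed matrix $W^T=(W_{ba})$ satisfies $W^T\ge-M^2\sqrt\kappa$.*

*Proof.* Let $P=(W+\Delta)^{1/2}$ with $\Delta>0$. The integral representation of the square root gives $\|[P,O]\|\le\|[W,O]\|/2\sqrt\Delta$ for bounded $O$. Apply this with $O=1\otimes W_{cd}$ and then with $O=1\otimes P_{ab}$. We find $\|[P_{ab},P_{cd}]\|\le M^2\kappa/4\Delta$.

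The matrix $P^T$ is self-adjoint, and $W^T+\Delta-(P^T)^2$ has entries $\sum_c[P_{bc},P_{ca}]$. Hence $W^T\ge-\Delta-M^4\kappa/4\Delta$. Optimize over $\Delta$. ∎

The second lemma is a version of the joint measurement of Arthurs and Kelly [AK].

**Lemma A.2.** *Let $\Gamma_r=d\Gamma(\gamma_r)$, $1\le r\le N$, where $\gamma_r$ is self-adjoint with trace norm at most $T_r$. Assume that $\|\sum\tau_r\gamma_r\|\le C_0\max|\tau_r|$ for real $\tau$. For every vector $\Phi$ and $\theta>0$ there are vectors $\Phi_\xi$, $\xi\in\mathbb R^N$, and a probability measure $\mathsf P$ on $[-\theta,\theta]^N$, such that for all bounded $O$*
$$\int\langle\Phi_\xi,O\Phi_\xi\rangle\,d\xi=\int\langle e^{i\tau\cdot\Gamma}\Phi,Oe^{i\tau\cdot\Gamma}\Phi\rangle\,d\mathsf P(\tau),$$
$$\int\|(\Gamma_r-\xi_r)\Phi_\xi\|^2d\xi\le C\big(\theta^{-2}+C_0^2\theta^2T_r^2\big)\|\Phi\|^2.$$

*Proof.* Let $h(\tau)$ be a product of real, $L^2$-normalized smooth bumps on $[-\theta,\theta]$. Let $\Phi_\xi$ be the unitary Fourier transform of $\tau\mapsto h(\tau)e^{i\tau\cdot\Gamma}\Phi$. The first identity is Plancherel's theorem, with $d\mathsf P=h^2d\tau$.

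Multiplication by $\xi_r$ corresponds to $-i\partial_r$. On $h$ this derivative costs $C/\theta$. On the exponential it produces the factor $\int_0^1e^{is\tau\cdot\Gamma}\Gamma_re^{-is\tau\cdot\Gamma}ds$, which differs from $\Gamma_r$ by at most $2C_0\theta T_r$ in norm. ∎

In Section 5 the vectors $\Phi_\xi$ are normalized, and $\mathbb E$ is integration against their original squared norms.
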